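# Generic Shafarevich finiteness for hypersurfaces over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all but finitely many pairs $(n,d)$, we prove the Shafarevich conjecture for smooth hypersurfaces of dimension $n$ and degree $d$ outside a proper Zariski closed subset of the parameter space. This subset is independent of the number field and of the set of bad primes. Most cases follow from a general theorem: integral points are never Zariski dense on a variety carrying a geometric variation of Hodge structure with full symplectic or orthogonal monodromy and Hodge level at least four. The results are unconditional. In particular, we do not assume that Galois representations are semisimple.

## 1. Introduction

Let $U_{n,d}$ be the $\mathbb Z$-scheme of smooth hypersurfaces of degree $d\ge3$ in $\mathbb P^{n+1}$. The Shafarevich conjecture predicts that $U_{n,d}(\mathcal O_{K,S})$ is finite up to projective equivalence, for every number field $K$ and finite set of places $S$.

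### Previous results

Finiteness is known in special cases. These include plane curves [Fa], quartic surfaces and cubic fourfolds [An2], and sextic surfaces and complete intersections of Hodge level at most one [JL].

Lawrence and Venkatesh [LV] proved that $U_{n,d}(\mathbb Z[1/S])$ is not Zariski dense when $n\ge n_0$ and $d\ge d_0(n)$. Their theorem is over $\mathbb Q$ and rests on numerical inequalities among Hodge numbers. Ji [Ji] verified these for ambient dimension above $2000$ and large degree. In the range of [LV], Baldi, Klingler and Ullmo [BKU2] showed that the exceptional locus of positive period dimension can be taken independent of $S$.

Over general number fields, integral points are known to be sparse when counted by height [ELV]. The finiteness theorems of Lawrence–Sawin [LS] and Krämer–Maculan [KrM] use infinitely many local systems coming from an abelian variety, and do not apply to hypersurfaces in projective space.

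### New results

**Theorem 1.** *For all but finitely many pairs $(n,d)$ with $n\ge2$ and $d\ge3$, there is a proper Zariski closed subset $E\subset U_{n,d,\mathbb C}$ with the following property. For every number field $K\subset\mathbb C$ and every finite $S$, the hypersurfaces in $U_{n,d}(\mathcal O_{K,S})\setminus E$ form finitely many projective equivalence classes over $\overline{\mathbb Q}$. More precisely, this holds if*

1. *$n-2\lfloor (n+1)/d\rfloor\ge4$, or*
2. *$n\in\{2,3\}$ and $d$ exceeds an absolute constant.*

*The same conclusion holds for smooth complete intersections of any type of Hodge level at least $4$.*

Case 1 covers every pair with $n\ge4$ except thirteen:

| $d$ | excluded $n\geq 4$ |
|---|---|
| 3 | 4, 5, 6, 7, 8, 9, 11 |
| 4 | 4, 5, 7 |
| 5 | 4, 5 |
| 6 | 5 |

For the general theorem, let $X$ be a smooth, geometrically connected, quasi-projective variety over a number field $K_0\subset\mathbb C$. Let $f:Y\to X$ be smooth and projective. A *geometric variation* of weight $\omega$ is a subsystem $\mathbb V\subset (R^\omega f_*\mathbb Q)_{\rm prim}$ that is the common kernel of finitely many maps induced by relative algebraic correspondences. Primitive and vanishing cohomology are examples.

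The *Hodge level* of $\mathbb V$ is $\max\{p-q:h^{p,q}\neq0\}$. Its *period dimension* $\rho$ is the generic rank of the period map. We write $E\subset X(\mathbb C)$ for the Hodge locus of positive period dimension: the union of the strict special subvarieties on which the period map is nonconstant.

**Theorem 2.** *Let $\mathbb V$ be a geometric variation whose connected algebraic monodromy group is the full symplectic or special orthogonal group of its polarization. Suppose that either*

- *the Hodge level is at least $4$, or*
- *the Hodge level is $3$ and every nonzero Hodge number is at least $\rho$.*

*Then for every number field $K_0\subset K\subset\mathbb C$ and every finite type model $\mathcal X$ of $X_K$ over $\mathcal O_{K,S}$, the set $\mathcal X(\mathcal O_{K,S})\setminus E$ lies in finitely many fibres of the period map. The set $E$ is proper and Zariski closed, so $\mathcal X(\mathcal O_{K,S})$ is not Zariski dense.*

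In level at least $4$ there is no condition on $\dim X$ or on the sizes of the Hodge numbers. For a quasi-finite period map, the conclusion is finiteness outside one fixed closed subset, as the strong Lang–Vojta conjecture predicts. The theorem also applies to sufficiently ample hypersurfaces in any smooth projective variety of dimension at least $5$ (§5).

We do not prove finiteness inside $E$, so the full Shafarevich conjecture remains open. Quintic threefolds are among the finitely many types that we do not cover.

### Method

We use the $p$-adic period maps of [LV]. The main difficulty is that Faltings' finiteness lemma controls only the semisimplification of a Galois representation.

We fix that semisimplification and then choose $p$ so that Frobenius generates a maximal torus. The Hodge filtration becomes a quiver representation, and global Galois subrepresentations become quiver subrepresentations (§3). Purity forces these quiver representations to be unstable or to lie in one fibre of a GIT quotient (§5). The unstable locus has codimension greater than the smallest interior Hodge number (§4). That number is at least $\rho$ (§2), which is the inequality needed to apply Ax–Schanuel.

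Adapting the prime to the Galois representation appears in another form in [LV, Lemma 10.4]. Our pair of conjugate embeddings replaces the friendly places of [LV]. The idea of bounding $\rho$ linearly in the Hodge numbers through unlikely intersections is due to Khelifa [Kh].

## 2. Period maps

Let $G$ be the connected algebraic monodromy group, and let $\check{\mathcal D}$ be the $G(\mathbb C)$-orbit of the Hodge filtration. Write $\Phi$ for a local period map to $\check{\mathcal D}$. We work under the following hypothesis.

> **(H)** $G$ is $\mathbb Q$-simple and equals the derived generic Mumford–Tate group. Its Lie algebra has a nonzero Hodge component of type $(k,-k)$ with $k\ge3$.

In the setting of Theorem 2, index the Hodge filtration and the Hodge numbers $h_j$ by $j=p-\omega/2$. Let $2J$ be the Hodge level. Then $h_j=h_{-j}>0$ for $j=-J,-J+1,\dots,J$, because by Griffiths transversality a gap would give a proper flat subbundle. The form is symmetric when $J$ is an integer and alternating otherwise. Thus $G$ is simple, and (H) holds with $k=2J-1$ or $k=2J$ respectively.

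We use three known results.

- The fibres of the global period map are algebraic [BKT].
- Under (H), $E$ is a finite union of strict special subvarieties [BKU1, Theorem 1.5].
- **Ax–Schanuel** [BT, Theorem 1.1]. Let $B\subset\check{\mathcal D}$ be closed algebraic, and let $U$ be an irreducible analytic component of $\Phi^{-1}(B)$. If $\operatorname{codim}_XU<\operatorname{codim}B$, then $U$ lies in a proper weakly special subvariety of $X$.

**Lemma 2.1.** *Assume (H). Let $x\notin E$, and let $U$ be an irreducible component of the germ of $\Phi^{-1}(B)$ at $x$. If $\operatorname{codim}_XU<\operatorname{codim}B$, or if $\operatorname{codim}B\ge\rho$, then $\Phi$ is constant on $U$.*

*Proof.* Suppose $\Phi|_U$ is nonconstant. Near a general point, $U$ strictly contains the fibre of $\Phi$ through that point, so $\operatorname{codim}_XU<\rho$. In either case, Ax–Schanuel puts $U$ in a proper weakly special subvariety $Z$ of positive period dimension.

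The connected monodromy group of $Z$ is nontrivial and smaller than $G$. If $Z$ were Hodge generic, this group would be normal in $G$ [An1], contradicting (H). So $x\in Z\subset E$, a contradiction. ∎

**Lemma 2.2.** *In the setting of Theorem 2, $\rho\le h_j$ for $0\le j<J$.*

*Proof.* Choose $x\notin E$ at which $d\Phi$ has rank $\rho$. Put $V=\mathbb V_{x,\mathbb C}$, choose $0\ne u\in F_x^{j+1}$, and let $B=\{F:u\in F^{j+1}\}$.

The orbit $Gu$ consists of all nonzero isotropic vectors. Counting pairs $(u',F)$ with $0\neq u'\in F^{j+1}$ gives
$$\operatorname{codim}B=\dim Gu-\dim F^{j+1}.$$
This is $\sum_{i\le j}h_i$ in the symplectic case, and one less in the orthogonal case, where $J\ge2$. In both cases it exceeds $h_j$.

On the other hand, the germ $\Phi^{-1}(B)$ is cut out by $h_j$ equations. This is the classical argument for Hodge loci [Vo, §5.3]. Extend $u$ to a flat section and split the Hodge filtration holomorphically. Write $u=u_++u_j+u_-$, with components of degrees $>j$, $j$ and $<j$. Along any curve germ through $x$ on which $u_j=0$, Griffiths transversality gives $\nabla u_-\equiv0 \bmod F^j$. This is a linear differential equation for $u_-$ with $u_-(x)=0$. Hence $u_-=0$, and $\Phi^{-1}(B)=\{u_j=0\}$.

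By Lemma 2.1, this germ lies in a fibre of $\Phi$. That fibre has codimension $\rho$, so $\rho\le h_j$. ∎

### The $p$-adic period map

We recall the construction of [LV, §3]. Enlarge $S$ so that $\mathcal X$ is smooth and $f$ extends to a smooth projective family over it, with locally free de Rham cohomology. Let $p$ be an odd prime below no place of $S$, and let $\tau:K\to\mathbb Q_p$ be an embedding.

The points congruent modulo $p$ to a given point of $\mathcal X(\mathbb Z_p)$ form a closed polydisc $\Omega$. On $\Omega$, Gauss–Manin transport identifies the de Rham cohomologies of the fibres. At $\mathbb Z_p$-points it is compatible with crystalline Frobenius $\varphi$, which is linear. The de Rham fibres of $\mathbb V$ are thereby identified with one space $D$, carrying $\varphi$ and a bilinear form. We take coefficients in $\overline{\mathbb Q}_p$.

The Hodge filtration defines a rigid analytic map $\Phi_\tau:\Omega\to\mathcal F$. Here $\mathcal F$ is the variety of self-dual flags in $D$ of the given type. In the setting of Theorem 2 it is a form of $\check{\mathcal D}$.

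**Lemma 2.3** (compare [LV, §9]). *If $B\subset\mathcal F$ is closed of codimension at least $\rho$, then the $K$-points of $\Phi_\tau^{-1}(B)$ outside $E$ lie in finitely many fibres of the complex period map.*

*Proof.* Choose an isomorphism $\iota:\mathbb C_p\to\mathbb C$ such that $\iota\tau$ is the given embedding of $K$. Over $\mathbb C_p$, the affinoid $\Phi_\tau^{-1}(B)$ has finitely many irreducible components. Let $A$ be one that contains a $K$-point $x\notin E$.

Identify $D$ with the de Rham fibre at $x$. The Taylor series at $x$ of $\Phi_\tau$ and $\Phi$ are computed from the same algebraic connection, so they correspond under $\iota$.

By Lemma 2.1, the germ of $\Phi^{-1}(\iota B)$ at $x$ lies in the algebraic fibre $N$ of the period map through $x$. So a power of the ideal of $N$ lies in the ideal of this germ. This inclusion passes to formal completions and then, by faithful flatness, to the rigid analytic local ring. Hence $A\subset\iota^{-1}N$ near $x$, and therefore everywhere by irreducibility. ∎

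## 3. From integral points to quiver representations

For a graded vector space $D=\bigoplus D^j$, put
$$\mathcal R(D)=\bigoplus_{i>j}\operatorname{Hom}(D^i,D^j),\qquad F_0^j=\bigoplus_{i\ge j}D^i,\qquad \theta(D)=\sum_j j\dim D^j .$$
An element $y\in\mathcal R(D)$ is a representation of the quiver with one arrow $i\to j$ for each $i>j$. Its subrepresentations are the graded $y$-stable subspaces. The map $y\mapsto\exp(y)F_0$ is an open immersion of $\mathcal R(D)$ into the flag variety.

Suppose $D$ has a nondegenerate symmetric or alternating form pairing $D^j$ with $D^{-j}$. Let $\mathfrak n\subset\mathcal R(D)$ be the subspace of skew-adjoint elements. The same map is then an open immersion $\mathfrak n\to\mathcal F$.

**Proposition 3.1.** *The set $\mathcal X(\mathcal O_{K,S})$ is a finite union of subsets $\Sigma$ with the following property. After enlarging $K$, there are a prime $p$ as above and embeddings $\tau_+,\tau_-:K\to\mathbb Q_p$ such that, for each sign, $\Sigma$ lies in one polydisc, with associated space $D^\pm$. There are a self-dual grading of $D^\pm$ and quiver representations $A_1^\pm,\dots,A_s^\pm$, all independent of $x\in\Sigma$, such that:*

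*(a) $\Phi_{\tau_\pm}(x)=\exp(y_x^\pm)F_0$ with $y_x^\pm\in\mathfrak n$;*

*(b) $(D^\pm,y_x^\pm)$ has a filtration by subrepresentations $D_i^\pm(x)$ with $D^\pm_i(x)/D^\pm_{i-1}(x)\simeq A_i^\pm$;*

*(c) $\dim A_i^+=\dim A_i^-$ and $\theta(A_i^+)+\theta(A_i^-)=0$ for all $i$.*

We need a lemma on algebraic groups that need not be reductive. Write $F_\mu$ for the decreasing filtration defined by a cocharacter $\mu$.

**Lemma 3.2.** *Let $H$ be a connected linear algebraic group over an algebraically closed field of characteristic zero. Let $T$ be a maximal torus and $\mu$ a cocharacter of $H$. Then $F_\mu=\exp(y)F_\nu$ for some cocharacter $\nu$ of $T$ conjugate to $\mu$, and some $y\in\operatorname{Lie}H$ having only negative $\nu$-weights.*

*Proof.* Choose a Levi decomposition $H=U\rtimes L$ with $T\subset L$. Write $F_\mu=ulF_{\nu_0}$ with $u\in U$, $l\in L$ and $\nu_0$ a cocharacter of $T$.

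The Weyl translates of the big cell cover every flag variety of $L$. So $lF_{\nu_0}=gF_\nu$, where $\nu$ is a Weyl conjugate of $\nu_0$ and $g$ lies in the unipotent subgroup of $L$ of negative $\nu$-weights.

In $U$, factor $g^{-1}ug=u_{<0}u_{\ge0}$ according to $\nu$-weights. Then $F_\mu=gu_{<0}F_\nu$. Take $y=\log(gu_{<0})$. ∎

*Proof of Proposition 3.1.* We repeatedly partition the integral points into finitely many subsets, and call any one of them $\Sigma$.

**Step 1: the prime.** Fix a prime $\ell$. By Faltings' lemma [LV, Lemma 2.3], the Galois representations $H^\omega(Y_{\bar x},\mathbb Q_\ell)$ have finitely many semisimplifications. Assume the semisimplification is constant on $\Sigma$. Then the Frobenius polynomials $P_v\in\mathbb Z[t]$ are independent of $x$. By Chebotarev, so is the semisimplification of $H^\omega(Y_{\bar x},\mathbb Q_p)$ for every $p$.

We use Serre's theorems on Frobenius tori ([Se2]; see also [LP]). The rank $r$ of the Zariski closure of the Galois image is independent of the coefficient prime. Moreover, once $K$ is large enough, the roots of $P_v$ generate a free abelian group of rank $r$ for a set of places $v$ of density one.

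Take $K$ this large and Galois over $\mathbb Q$. Choose a large prime $p$, totally split in $K$, all of whose places lie in this set. Choose $\tau_+:K\to\mathbb Q_p$ and put $\tau_-=\tau_+c$, where $c$ is complex conjugation on $K$.

Partition so that $\Sigma$ lies in one polydisc for each sign. For each $x$, choose a composition series of the global Galois representation $\mathbb V_{\bar x}\otimes\overline{\mathbb Q}_p$. Partition again so that its ordered list of irreducible quotients $U_1,\dots,U_s$ is independent of $x$.

**Step 2: the grading.** Fix $\tau\in\{\tau_+,\tau_-\}$, with place $v$. Let $G_x$ be the Zariski closure of the global Galois image on $H^\omega(Y_{\bar x},\overline{\mathbb Q}_p)$.

Every algebraic representation of $G_x$ is crystalline at $v$. Thus $D_{\rm cris}$ at $v$ is a fibre functor on $\operatorname{Rep}G_x$, equipped with a tensor automorphism $\varphi$ and an exact tensor filtration. Its automorphism group $H_x$ is isomorphic to $G_x$, because the coefficient field is algebraically closed. The filtration is split by a cocharacter $\mu$ of $H_x$ [Sa, IV.2.4].

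The crystalline comparison theorem is compatible with cup products and correspondences. So $H_x$ acts faithfully on $H^\omega_{\rm dR}(Y_x)\otimes_\tau\overline{\mathbb Q}_p$, preserves $D$, and acts on $D$ by similitudes. It also preserves the subspaces $D_i(x)\subset D$ obtained from the composition series.

By [KaM], the characteristic polynomial of $\varphi$ on $H^\omega_{\rm dR}$ is $P_v$. The semisimple part of $\varphi$ therefore generates a Zariski dense subgroup of a torus $T$ of dimension $r$. Hence **$T$ is a maximal torus of $H_x$, and it is the same torus for all $x\in\Sigma$.**

Lemma 3.2, applied to $H_x^\circ$, gives $\Phi_\tau(x)=\exp(y_x)F_\nu$. The weights of $\nu$ on $H^\omega_{\rm dR}$ lie in $[0,\omega]$, so there are finitely many possible $\nu$. Partition so that $\nu$ is constant, and grade $D$ by the $\nu$-weight minus $\omega/2$. This grading is self-dual. The element $y_x$ is a nilpotent infinitesimal similitude, so it is skew-adjoint. This proves (a).

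**Step 3: the quotients.** Each $D_i(x)$ is $H_x$-stable, hence graded and $y_x$-stable. The filtered $\varphi$-module $D_i(x)/D_{i-1}(x)$ is isomorphic to $D_{\rm cris}(U_i)$ for every $x$.

The degree of a generalized eigenvector of $\varphi$ depends only on its eigenvalue. So an isomorphism between these filtered $\varphi$-modules for $x$ and $x'$ preserves the gradings. It carries $\exp(y_x)F_0$ to $\exp(y_{x'})F_0$. Since $y\mapsto\exp(y)F_0$ is injective, it intertwines the operators induced by $y_x$ and $y_{x'}$. This proves (b).

**Step 4: purity.** The character $\det U_i$ is crystalline above $p$, so it comes from an algebraic Hecke character [Se1, Chapter III]. Its infinity type at $\tau_\pm$ is the Hodge degree $\theta(A_i^\pm)+\frac\omega2\dim U_i$. The infinity types of an algebraic Hecke character at complex conjugate embeddings add up to its weight. Here that weight is $\omega\dim U_i$, which proves (c). ∎

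## 4. The codimension of the unstable locus

Let $D$ be self-dual and graded, with $h_j=\dim D^j>0$ for $j=-J,\dots,J$. The form is symmetric if $J\in\mathbb Z$ and alternating otherwise. Call $y\in\mathfrak n$ *unstable* if it has a subrepresentation $W$ with $\theta(W)>0$. These elements form a closed subset $\mathfrak n^{\rm us}$. Put
$$\delta=\min_{0\le j<J}h_j\quad\text{if }J\ge2,\qquad \delta=\min(h_{1/2},h_{3/2})\quad\text{if }J=\tfrac32 .$$

**Theorem 4.1.** *$\operatorname{codim}_{\mathfrak n}\mathfrak n^{\rm us}\ge\delta+1$.*

### 4.1. Counting conditions

For a graded subspace $W$, put $w_j=\dim W^j$ and $\Delta_j=w_j-w_{-j}$. Then $\theta(W)=\sum_{j>0}j\Delta_j$. If $W$ is a subrepresentation, so is $W\cap W^\perp$, and it has the same $\Delta_j$. **For the rest of §4, all subrepresentations are isotropic.**

Let $\mathsf S$ denote $\wedge^2$ in the orthogonal case and $\operatorname{Sym}^2$ in the symplectic case. The map $y\mapsto\langle y\,\cdot,\cdot\rangle$ identifies $\mathfrak n$ with the dual of $(\mathsf SD)^{>0}$. Write $W^\perp=W\oplus M$ with $M$ graded, and put $m_j=\dim M^j=h_j-w_j-w_{-j}$.

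The subspace $W$ is $y$-stable exactly when $y$ kills $(\mathsf SW\oplus W\otimes M)^{>0}$. The graded isotropic subspaces with given $w_j$ form a variety of dimension $\dim(\mathsf SW\oplus W\otimes M)^0$. So the existence of such a subrepresentation has codimension at least
$$\kappa=\dim(\mathsf SW\oplus W\otimes M)^{>0}-\dim(\mathsf SW\oplus W\otimes M)^0. \tag{1}$$
This number can be negative. We improve the choice of $W$ in three ways. There are finitely many dimension vectors, so it suffices to bound the resulting count for each one.

**Forgetting.** We may forget pairs of opposite vertices and adjoint pairs of arrows. This is a linear projection of $\mathfrak n$. In (1) we then count only the arrows and vertices retained.

**Framing.** Let $t>0$. A *frame* is a subspace $A\subset D^t$ killed by the arrow $t\to-t$. If $\Delta_t\ge a\geq 0$, then $W^t$ contains a frame of dimension $a$. The pairs (arrow $t\to-t$, frame of dimension $a$) form a variety whose dimension is that of the space of such arrows minus $\dim\mathsf SA$.

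Let $D'$ be the sum of the spaces at a symmetric set of vertices strictly between $-t$ and $t$. We may retain only $A$ and a subrepresentation $W'\subset D'$ containing the images of $A$. The count for $W'$ then increases by
$$a\dim(D'/W')+\dim\mathsf SA. \tag{2}$$

**Minimizing.** We take $W$ minimal subject to a lower bound on a positive combination of some of the $\Delta_j$, $j>0$, and to containing the images of the frame, if there is one. Let $I_j$ be the frame dimension (zero if there is no frame) plus the sum of the $w_i$ over retained arrows $i\to j$ with $i\neq-j$.

If $w_j$ does not occur in the bound and no retained arrow goes from $-j$ to $j$, minimality gives
$$w_j\le I_j. \tag{3}$$
For $j>0$, it gives
$$w_{-j}\le I_j+I_{-j}. \tag{4}$$
Indeed, if (4) fails, choose a hyperplane of $W^{-j}$ containing the images of the other arrows into $-j$ and the images of everything arriving at $j$. Replace $W^{-j}$ by this hyperplane and $W^j$ by its preimage in $W^j$. This is a smaller subrepresentation, and $\Delta_j$ has not decreased.

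### 4.2. The orthogonal case

**Lemma 4.2.** *Let $J=2$. The existence of a subrepresentation with $2\Delta_2+\Delta_1\ge1$ has codimension greater than $\min(h_0,h_1)$.*

*Proof.* Call $1,0,-1$ the inner vertices. Write
$$\alpha=w_1,\quad z=w_0,\quad \beta=w_{-1},\quad \Delta=\alpha-\beta,\quad k=\alpha-z,\quad w=\alpha+z+\beta.$$
Then $h_1=m_1+\alpha+\beta$, $h_0=m_0+2z$ and $w=3z+2k-\Delta$. For the inner vertices, (1) is
$$\begin{aligned}\kappa_{\rm in}&=\alpha(m_1+m_0)+zm_1+\tbinom\alpha2+\alpha z-\Big[(\alpha+\beta)m_1+zm_0+\alpha\beta+\tbinom z2\Big]\\&=m_1(\Delta-k)+m_0k+\alpha\Delta-\tfrac{k(k+1)}2 .\end{aligned}$$

**Case I: the inner representation has a subrepresentation with $\Delta\ge2$.** Take a minimal one. By (3) and (4), $0\le k\le\Delta$. If $k=0$, then $\kappa_{\rm in}\ge m_1+2\alpha>h_1$. If $k\ge1$, then
$$\kappa_{\rm in}\ge m_0+z\Delta+k\big(\Delta-\tfrac{k+1}2\big)>h_0 .$$

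We now exclude Case I. Thus $\Delta\le1$ for every subrepresentation, and the given one has $\Delta_2\ge0$.

**Case II: some subrepresentation has $2\Delta_2+\Delta\ge1$ and $\Delta_2\ge1$.** Frame at the vertex $2$. Choose the frame and the inner subrepresentation jointly minimal subject to $a\ge1$ and $e:=2a+\Delta\ge1$. Then $a=1$ if $\Delta\ge0$. By (3) and (4), $-a\le k\le e$. Adding (2) gives
$$\kappa=m_1(e-k)+m_0(a+k)+R,$$
where
$$\begin{aligned}R&=(a+e)z+k\big(e-\tfrac{k+1}2\big)+\tbinom a2-a\Delta\\&=(a+e)\alpha-k\big(a+\tfrac{k+1}2\big)+\tbinom a2-a\Delta .\end{aligned}$$

If $k<0$, the second expression gives $R\ge2\alpha+1-\Delta=\alpha+\beta+1$. So $\kappa>h_1$.

If $k\ge0$, it suffices to show $R>2z$, since then $\kappa>h_0$. For $\Delta<0$ this follows from the first expression. For $\Delta=0$ and $\Delta=1$, the difference $R-2z$ equals, respectively,
$$z+\tfrac{k(3-k)}2\quad(k\le2),\qquad 2z+\tfrac{k(5-k)}2-1\quad(k\le3).$$
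These are positive unless $z=k=0$. In that case the inner subrepresentation is zero and $\kappa=2h_1+h_0$.

**Case III: every subrepresentation with $2\Delta_2+\Delta\ge1$ has $\Delta=1$ and $\Delta_2=0$.** Take a minimal one on all five vertices, and put $a=w_2=w_{-2}$. Then $\alpha\ge1$. By (3) and (4), $-a\le k\le2a+1$ and $a\le w$. Formula (1) reads
$$\kappa=\kappa_{\rm in}+m_2(w-a)+a(2m_1+m_0+w)-\tfrac{a(a+1)}2 .$$

If $a=0$, then $m_2\ge1$ and $k\in\{0,1\}$. For $k=0$ we get $\kappa\ge m_1+\alpha+w>h_1$. For $k=1$ we get $\kappa\ge m_0+z+w>h_0$.

If $a\ge1$, drop the term $m_2(w-a)$. What remains is nondecreasing in the integer $a\le w$. We may therefore replace $a$ by $b=\max(1,-k,\lfloor k/2\rfloor)\le a$, obtaining
$$\kappa\ge m_1(2b+1-k)+m_0(b+k)+R,\qquad R=bw-\tfrac{b(b+1)}2+\alpha-\tfrac{k(k+1)}2 .$$
The coefficients of $m_1$ and $m_0$ are nonnegative.

For $k=0$ we have $R=4\alpha-2$, and for $k<0$ we have $R=b(3\alpha-1)+\alpha$. Both are at least $2\alpha=\alpha+\beta+1$, so $\kappa>h_1$.

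For $k\ge1$,
$$R=(3b+1)z+b\big(2k-1-\tfrac{b+1}2\big)-\tfrac{k(k-1)}2\ge4z .$$
This is an equality for $k=1$. For $k\ge2$ it follows from $(k-1)/2\le b\le2k-3$. Since $b+k\ge2$, we get $\kappa\ge2h_0>h_0$. ∎

*Proof of Theorem 4.1 for integral $J$.* We claim that $\theta(W)>0$ forces $2\Delta_j+\Delta_i\ge1$ for some $j>i\ge1$. Suppose not. Then at most one $\Delta_t$ with $t\geq1$ is positive, and one must be. If $t=1$, then $\theta(W)\le\Delta_1+2\Delta_2\le0$. If $t\ge2$, then
$$\theta(W)\le t\Delta_t+(t-1)\Delta_{t-1}\le(2-t)\Delta_t\le0 .$$
This proves the claim. Retain the vertices $0,\pm i,\pm j$ and apply Lemma 4.2. Since $i<J$, the codimension exceeds $\min(h_0,h_i)\ge\delta$. ∎

### 4.3. The symplectic case

**Lemma 4.3.** *Let $i\ne j$ be positive. The existence of a subrepresentation with $\Delta_i+\Delta_j\ge1$ has codimension greater than $\min(h_i,h_j)$.*

*Proof.* Retain only the vertices $\pm i,\pm j$ and the arrows from $\{i,j\}$ to $\{-i,-j\}$, and minimize. By (4), the numbers $c_i=w_j-w_{-i}$ and $c_j=w_i-w_{-j}$ are nonnegative. Their sum is positive, so we may assume $c_i\ge1$. Formula (1) gives
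$$\kappa=(m_i+w_i)c_i+(m_j+w_j)c_j+\tfrac12\big[(w_i-w_j)^2+w_i+w_j\big].$$
The last term is at least $w_j>w_{-i}$. Hence $\kappa>h_i$. ∎

**Lemma 4.4.** *Let $j\ge3/2$. The existence of a subrepresentation of either of the following kinds has codimension greater than $\min(h_{1/2},h_j)$:*

- *$\Delta_j\ge1$;*
- *$j<J$, $\Delta_J\ge1$ and $3\Delta_J+\Delta_j\ge1$.*

*Proof.* Retain the vertices $\pm j,\pm\frac12$ and forget the arrow $\frac12\to-\frac12$. In the first case put $a=0$. In the second, frame at $J$ with $a=\Delta_J$. Minimize subject to $3a+\Delta_j\ge1$. Write
$$\alpha=w_j,\quad\beta=w_{-j},\quad z'=w_{1/2},\quad z''=w_{-1/2},\quad z=z'+z'',\quad s=a+\alpha .$$
By (3), (4) and the imposed bound,
$$s\ge1,\qquad z',z''\le s,\qquad \beta\le2a+\zeta,\quad\text{where }\zeta=\min(z,s-1).$$
Formulas (1) and (2) give
$$\kappa=m_j(2a+z-\beta)+m_{1/2}(2s-z)+R,\qquad R=sz-z'z''+\tbinom{s+1}2-(s-2a)\beta .$$

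Suppose $z\le2s-1$. We have $z'z''\le z^2/4$ and $(s-2a)\beta\le(s+\zeta)^2/4$. Hence
$$R-z\ge g(z):=(s-1)z-\tfrac{z^2}4+\tfrac{s(s+1)}2-\tfrac{(s+\zeta)^2}4 .$$
For $0\le z\le s-1$,
$$g(z)=\tfrac{z(s-z)}2-z+\tfrac s2+\tfrac{s^2}4>0.$$
On $[s-1,2s-1]$ the function $g$ is concave, and $g(2s-1)=(s^2-s+1)/2>0$. So $R>z$ and $\kappa>h_{1/2}$.

Suppose $z=2s$. Then $z'=z''=s$ and the coefficient of $m_j$ is positive. Moreover
$$R-\alpha-\beta=\big[s^2-(s-2a+1)\beta\big]+\big[\tbinom{s+1}2-\alpha\big].$$
The first bracket is positive, because $0\le\beta\le s+2a-1$ and $2a-1\neq0$. The second is nonnegative. So $\kappa>h_j$. ∎

*Proof of Theorem 4.1 for half-integral $J$.* If $J=3/2$, then $\theta(W)>0$ implies $\Delta_{3/2}\ge1$ or $\Delta_{1/2}+\Delta_{3/2}\ge1$. Lemma 4.4 or Lemma 4.3 applies.

Let $J\ge5/2$. By the two lemmas, outside a subset of codimension greater than $\delta$, every subrepresentation satisfies
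$$\Delta_j\le0\quad(\tfrac32\le j\le J-1),\qquad \Delta_J\le-\tfrac13\Delta_{J-1},\qquad\Delta_{1/2}\le-\Delta_{J-1}.$$
Then $\theta(W)\le\big(\frac{2J}3-\frac32\big)\Delta_{J-1}\le0$. ∎

## 5. Proof of Theorem 2 and first applications

We have $\rho\le\delta$, by Lemma 2.2 if $J\ge2$ and by hypothesis if $J=3/2$. Let $\Sigma$ be as in Proposition 3.1. It suffices to find, for one sign, a closed subset $C\subset\mathfrak n$ of codimension at least $\delta$ containing every $y_x$. Lemma 2.3, applied to the closure of $\exp(C)F_0$, then proves the theorem.

The numbers $\theta(D_i^\pm(x))$ are independent of $x$. Suppose one of them is nonzero. By Proposition 3.1(c), it is positive for one of the signs. For that sign, take $C=\mathfrak n^{\rm us}$.

Now suppose they all vanish, and take the sign $+$. The group $\mathcal G=\prod_j GL(D^j)$ acts on $\mathcal R(D)$. Put $\chi(g)=\prod_j\det(g_j)^{-2j}$. A *semi-invariant of weight $k\ge1$* is a polynomial $P$ on $\mathcal R(D)$ with $P(gy)=\chi(g)^kP(y)$. By King's criterion [Ki, Proposition 3.1], $y$ has a subrepresentation with $\theta>0$ if and only if all such semi-invariants vanish at $y$.

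Let $y^*\in\mathcal R(D)$ represent $\bigoplus A_i$. A cocharacter of $\mathcal G$ splitting the filtration $D_i(x)$ degenerates $y_x$ to $g_xy^*$ for some $g_x\in\mathcal G$. Since every $\theta(A_i)$ is zero, $\chi$ is trivial on this cocharacter. So for every semi-invariant $P$ of weight $k$,
$$P(y_x)=\chi(g_x)^kP(y^*). \tag{5}$$

If all semi-invariants vanish at $y^*$, take $C=\mathfrak n^{\rm us}$ again. Otherwise choose $P_0$, of weight $k_0$, with $P_0(y^*)\ne0$. Define $C\subset\mathfrak n$ by the equations
$$P(y)^{k_0}P_0(y^*)^k=P_0(y)^kP(y^*)^{k_0},$$
one for each semi-invariant $P$ of each weight $k$. By (5), $C$ contains every $y_x$.

The grading cocharacter preserves $C$ and contracts $\mathfrak n$ to $0$. So every irreducible component of $C$ contains $0$, where $P_0$ vanishes. By King's criterion, $C\cap\{P_0=0\}\subset\mathfrak n^{\rm us}$. The principal ideal theorem gives $\dim C\le\dim\mathfrak n^{\rm us}+1$. By Theorem 4.1, $\operatorname{codim}C\ge\delta$. This proves Theorem 2. ∎

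**Hypersurface sections.** By Deligne [De, §4.4], the monodromy of the vanishing cohomology of a Lefschetz pencil is absolutely irreducible, and is either finite or Zariski dense in the symplectic or orthogonal group. Finite monodromy would make the Hodge filtration flat, which is impossible in positive Hodge level.

Theorem 2 therefore applies to the smooth members of any very ample linear system whose vanishing cohomology has Hodge level at least $4$. On a variety of dimension $n+1\ge5$, this includes all sufficiently high powers of an ample line bundle, since the vanishing cohomology then has $h^{n,0}\ne0$.

**Complete intersections, and case 1 of Theorem 1.** For the same reason, Theorem 2 applies to primitive cohomology over the Hilbert scheme of smooth complete intersections of a type of Hodge level at least $4$.

By infinitesimal Torelli [Fl], the kernel of $d\Phi$ at every point is the tangent space to the orbit of the projective linear group. So each orbit is open in the fibre of the period map containing it. The fibres are algebraic, hence are finite unions of orbits. This proves the assertion on complete intersections.

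For hypersurfaces, Griffiths' description [Vo, Chapter 6] identifies $H^{n-q,q}_{\rm prim}$ with the part of degree $(q+1)d-n-2$ of the Jacobian ring. The least $q$ for which this is nonzero is $\lfloor(n+1)/d\rfloor$. The Hodge level is therefore $n-2\lfloor(n+1)/d\rfloor$, which gives case 1. ∎

## 6. Surfaces and threefolds

Let $n\in\{2,3\}$ and let $d$ be large. We use cyclic covers and a quadratic codimension estimate.

### 6.1. The variation

Let $X$ be the space of nonsingular forms $F$ of degree $d$ in $n+2$ variables, over $\mathbb Q(\mu_d)$. After enlarging $S$ so that $\mathcal O_{K,S}$ is principal, integral points of $U_{n,d}$ lift to integral points of $X$.

Let $Y_F=\{t^d=F\}\subset\mathbb P^{n+2}$. Let $\mathbb V$ be the part of its primitive cohomology of weight $\omega=n+1$ on which $\mu_d$ acts by primitive characters. This is a geometric variation, and $\mathbb V_{\mathbb C}=\bigoplus_b\mathbb V_b$, with $0<b<d$ prime to $d$.

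Let $R$ be the Jacobian ring of $F$. Its Hilbert series is $(1+u+\dots+u^{d-2})^{n+2}$, and Griffiths' description gives
$$\mathbb V_b^{\,\omega-q,q}\simeq R_{(q+1)d-n-2-b}.$$
For $n=3$ take $b=1$. For $n=2$ take $b$ prime to $d$ with $|b-d/2|\le2$. Then $\mathbb V_b$ has exactly four nonzero Hodge numbers. As $d\to\infty$ they are
$$M\cdot(1,\lambda,\lambda,1)+o(M), \tag{6}$$
where $(M,\lambda)=(d^4/24,\,11)$ for $n=3$ and $(M,\lambda)=(d^3/48,\,23)$ for $n=2$. In both cases $\rho\le\dim X=O(M)$.

By Macaulay duality, $R_d\to\operatorname{Hom}(R_e,R_{e+d})$ is injective when $R_e$ and $R_{e+d}$ are nonzero. So, as in §5, the fibres of the period map are finite unions of $GL_{n+2}$-orbits. In particular, $\mathbb V_b$ has infinite monodromy.

The meridians of the discriminant are conjugate and generate $\pi_1(X)$. By the Picard–Lefschetz formula for $t^d=\sum x_i^2$, they act on $\mathbb V_b$ as complex reflections with eigenvalue different from $\pm1$. There are no invariant vectors, because the loop $e^{2\pi is}F$ acts as a generator of $\mu_d$. So the vanishing cycles span $\mathbb V_b$. By Carlson and Toledo [CT, §§6–7], a unitary reflection group with these properties is finite or projectively Zariski dense. Hence $G_{\mathbb C}$ maps onto $SL(\mathbb V_b)$, and by Galois conjugation the same holds for every eigenspace.

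The derived Mumford–Tate group contains $G$ and preserves the eigenspaces. Exactly one of its complex simple factors acts nontrivially on each eigenspace, and Galois permutes the eigenspaces transitively. It is therefore $\mathbb Q$-simple, and equals its normal subgroup $G$. Since $\mathbb V_b$ has four Hodge types, (H) holds. The set $E$ is $GL_{n+2}$-stable, so it descends to a proper closed subset of $U_{n,d,\mathbb C}$.

The maps from $\check{\mathcal D}$ to the flag varieties of $\mathbb V_b$ and $\mathbb V_{d-b}$ are homogeneous fibrations, so taking preimages preserves codimension. Lemma 2.3 therefore holds for these flag varieties, with the same proof.

Apply the proof of Proposition 3.1 to the étale eigenspace on which $\zeta\in\mu_d(K)$ acts by $\tau_+(\zeta)^b$. Its crystalline realizations at $\tau_+$ and $\tau_-$ are the de Rham fibres of $\mathbb V_b$ and $\mathbb V_{d-b}$. The bilinear form was used only to obtain self-duality and skew-adjointness. So (a), (b) and (c) hold with $\mathfrak n$ replaced by $\mathcal R(D^\pm)$.

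Since $\rho=O(M)$, case 2 of Theorem 1 follows from Lemma 2.3 and the next lemma.

### 6.2. A quadratic estimate

**Lemma 6.1.** *Let $C^\pm\subset\mathcal R(D^\pm)$ be the set of representations having a filtration with successive quotients $A_1^\pm,\dots,A_s^\pm$. There is an absolute constant $c>0$ such that, for all large $d$, one of $C^+$ and $C^-$ has codimension at least $cM^2$.*

*Proof.* For each sign, label the four degrees $0,1,2,3$ in increasing order. Fix a small $\varepsilon>0$, and take $d$ large in terms of $\varepsilon$. All implied constants are absolute.

The degrees of $D^-$ are the negatives of those of $D^+$. So if $w^\pm$ is the dimension vector of $D_i^\pm$, property (c) becomes
$$3(w_3^+-w_0^+)+(w_2^+-w_1^+)+3(w_3^--w_0^-)+(w_2^--w_1^-)=0. \tag{7}$$

Suppose that, for some $i$, one of these four differences is at least $\varepsilon M$. For the corresponding sign, the arrow $3\to0$ or $2\to1$ has kernel of dimension at least $\varepsilon M$ throughout $C^\pm$. By (6), the dimensions of its source and target differ by $o(M)$. This rank condition has codimension at least $\varepsilon^2M^2/2$, as required.

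Otherwise (7) shows that all four differences are $O(\varepsilon M)$ in absolute value, for every $i$. Take the sign $+$, and let $i$ be least with $\dim D_i^3\ge h_3/2$. Let $P=D_i$ and $Q=D/D_{i-1}$, with dimension vectors $(\alpha_j)$ and $(\beta_j)$. Both vectors are symmetric under $j\mapsto3-j$ up to $O(\varepsilon M)$, and
$$\alpha_0,\alpha_3,\beta_0,\beta_3\ge M/2-O(\varepsilon M).$$
Since $\lambda>4$,
$$\alpha_1+\beta_2\ge h_1-O(\varepsilon M)>2h_3+2h_0.$$
So $\alpha_1\ge2\alpha_3$ or $\beta_2\ge2\beta_0$. Passing to dual representations exchanges these alternatives, so assume the first.

Identify $D$ with $\bigoplus A_l$, with operator $y^*$ and its standard filtration $D_l$. Put
$$\mathfrak u=\{\eta\in\mathcal R(D):\eta D_l\subset D_{l-1}\text{ for all }l\}.$$
Then $C^+$ is the image of $\mathcal G\times(y^*+\mathfrak u)$, where $\mathcal G=\prod GL(D^j)$. The differential of this map at $(1,y)$ has image $[\operatorname{Lie}\mathcal G,y]+\mathfrak u$. It suffices to bound the codimension of this space for every $y\in y^*+\mathfrak u$.

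Define a subrepresentation $N\subset P$ as follows. Put $N^3=P^3$ and $N^0=P^0$. Let $N^2$ be the image of $P^3$ in $P^2$, of dimension $\gamma\le\alpha_3$. Let $N^1\subset P^1$ be a subspace of dimension $2\alpha_3$ containing the images of $N^3$ and $N^2$.

Restriction to $N$ followed by projection to $Q$ maps $\mathcal R(D)$ onto the cokernel of
$$\bigoplus_j\operatorname{Hom}(N^j,Q^j)\longrightarrow\bigoplus_{j>k}\operatorname{Hom}(N^j,Q^k),\qquad\xi\longmapsto\xi y-y\xi .$$
This surjection kills both $\mathfrak u$ and $[\operatorname{Lie}\mathcal G,y]$. The dimension of the cokernel is at least the dimension of the target minus that of the source, which is
$$(\alpha_3-\gamma)(\beta_2-\beta_1)+\beta_0(3\alpha_3+\gamma-\alpha_0)-\alpha_3\beta_3\ \ge\ \alpha_3\beta_3-O(\varepsilon M^2).$$
For $\varepsilon$ small enough, this is at least $M^2/5$. ∎

This completes the proof of Theorem 1.
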